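\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\KK}{\mathbb{K}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title{On the Artin Function of Equations in Two Unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center} 2020 Mathematics Subject Classification: 13B40 (primary), 14B12, 14H20 (secondary)\end{center}
\begin{center} Keywords: Artin function, Curves, Logarithmic forms, Approximate roots.\end{center}

\begin{abstract}
The Artin function of a polynomial system over $A=k[[x_1,\ldots,x_m]]$ measures how close its approximate solutions are to exact ones. Spivakovsky conjectured that it is linearly bounded, and Rond gave a counterexample in three unknowns. We prove the conjecture for all systems in two unknowns, for every $m$ and arbitrary coefficients in $A$, when $k$ has characteristic zero. More generally, it holds for every system of dimension at most one over the fraction field of $A$. For $X^p-Y^q$ with $p,q\geq 2$ coprime, $m\geq2$ and $k$ algebraically closed, we show that the Artin function is $(p+q)c-\Theta(\sqrt c)$.
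\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic zero and let $A=k[[x_1,\ldots,x_m]]$, with maximal ideal $\mm$, order valuation $\nu$ and fraction field $K$. Consider a finite system $F$ of polynomials in $A[Y_1,\ldots,Y_r]$. By the Strong Approximation Theorem (see \cite{artin} and \cite{pfister}), for each $c$ there is an $N\in\mathbb N$ such that every $\sigma\in A^r$ with $\nu(F(\sigma))\geq N$ is congruent modulo $\mm^c$ to a solution of $F=0$. The least such $N$ is denoted by $\beta_F(c)$, and $\beta_F$ is the {\it Artin function} of $F$.

For $m=1$, Greenberg \cite{greenberg} proved that $\beta_F$ is linearly bounded, and Hickel \cite{hickel} computed it for plane branches. Spivakovsky \cite{spivakovsky} conjectured a linear bound for every $m$. The Artin--Rees lemma and Izumi's theorem are instances of such a bound (see \cite{survey}). However, Rond \cite{rond1} showed that it fails for $X^2-ZY^2$ as soon as $m\geq2$.

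This leaves the case of two unknowns. In \cite{rond2}, Rond obtained a linear bound for a {\it homogeneous} polynomial in $A[X,Y]$ by Diophantine approximation. In \cite{rond3}, for $m=2$ and $k$ algebraically closed, he gave a doubly exponential bound for binomial systems. To our knowledge this is the best published bound even for $X^2-Y^3$, and no bound on the growth of $\beta_F$ has been published for a general $F\in A[X,Y]$.

In this work we settle the case of two unknowns in characteristic zero. We prove in Theorem \ref{main} that, for any $m$ and $r$,
$$\dim \frac{K[Y_1,\ldots,Y_r]}{\langle F\rangle}\leq 1\quad\Longrightarrow\quad \beta_F(c)\leq\lambda c\ \mbox{ for some $\lambda$ and all } c\geq1.$$
By Rond's example, the hypothesis cannot be relaxed to dimension two. Since the coefficients are arbitrary elements of $A$, the system defines a family of curves over $\Spec A$. Its generic fibre may be singular, and it may degenerate in any codimension. We treat separately the generic fibre, the fibres in codimension one, and those in higher codimension.

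Section 2 contains a division estimate on non-archimedean discs, which will lift approximate solutions to the normalization of the generic fibre. In Section 3 we construct a logarithmic form along a solution and use it to deal with degenerations in codimension at least two. In Section 4 we remove the degenerations in codimension one and obtain the main theorem.

In Section 5 we consider $X^p-Y^q$ with $2\leq p<q$ coprime and $m\geq2$. We prove that $\beta(c)\leq(p+q)c$ and that, for $k$ algebraically closed, the difference $(p+q)c-\beta(c)$ has order exactly $\sqrt c$. In particular, the Artin function of the cusp is asymptotic to $5c$ and is not eventually affine.

\section{Approximate solutions and division on discs}

In view of Greenberg's theorem we assume $m\geq2$. The order of a vector is the minimum of the orders of its entries. For an $A$-algebra $B$ we write $B_K=B\otimes_AK$. Besides the Strong Approximation Theorem, we need three classical results.

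\begin{theorem}[Izumi \cite{izumi}, Rees \cite{rees}]\label{izumi}
Let $\pi\in A$ be irreducible and let $\nu_\pi(a)=\sup\{j;\ a\in\pi A+\mm^j\}$. There is a constant $C$ such that $\nu_\pi(ab)\leq C(\nu_\pi(a)+\nu_\pi(b)+1)$ for all $a,b\in A$.
\end{theorem}

\begin{theorem}[Elkik \cite{elkik}]\label{elkik}
Let $\cO$ be a Noetherian ring that is $z$-adically complete for some $z\in\cO$. Suppose that $\cO[Y]/\langle F\rangle$ is smooth over $\cO$ after inverting $z$. Then there is $n_0\geq 1$ such that every solution of $F$ modulo $z^{n_0}$ is congruent modulo $z$ to a solution in $\cO$.
\end{theorem}

\begin{theorem}[N\'eron; see \cite{artin}, Section 4, and \cite{stacks}]\label{neron}
Let $R\subseteq\Lambda$ be discrete valuation rings containing $\mathbb Q$, with a common uniformizer $\pi$. Let $B$ be a flat finitely generated $R$-algebra with smooth generic fibre, let $B\to\Lambda$ be an $R$-homomorphism, and let $\mathfrak p$ be the inverse image of $\pi\Lambda$. After finitely many replacements of $B$ by $B[\mathfrak p/\pi]$, the algebra $B$ is smooth over $R$ at $\mathfrak p$.
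\end{theorem}

We now regard the elements of $A$ as functions of one variable. Take indeterminates $t_1,\ldots,t_{m-1}$ and put
$$k'=k(t_1,\ldots,t_{m-1}),\qquad x_i'=x_i-t_ix_m,\qquad y=x_m,\qquad \tilde A=k'[[x',y]]\supset A.$$
Every nonzero $g\in A$ is a unit of $\tilde A$ times a Weierstrass polynomial in $y$ of degree $\nu(g)$. Let $\KK$ be the completed algebraic closure of $\Frac k'[[x']]$ for the absolute value $|a|=2^{-\nu(a)}$. Its residue characteristic is zero and $|\KK^*|=2^{\mathbb Q}$.

By a {\it disc} we mean a closed disc $D=D(a,\rho)\subseteq D_0:=D(0,\frac12)$ in $\KK$ with $\rho>0$. The ring $\cO(D)$ of power series converging on $D$ contains $\tilde A$. It has the multiplicative norm
$$\Big|\sum u_j(y-a)^j\Big|_D=\max_j|u_j|\rho^j,$$
which extends to fractions. For $f\in\tilde A$ we have
\begin{equation}\label{maximum}
|f|_D\leq|f|_{D_0}=2^{-\nu(f)}.
\end{equation}
The roots $a_1,\ldots,a_{\nu(g)}$ of the Weierstrass polynomial of $g\in A\setminus\{0\}$ lie in $D_0$, and
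\begin{equation}\label{product}
|g|_{D(a,\rho)}=\prod_i\max\{\rho,|a-a_i|\}.
\end{equation}

We call $D$ {\it irrational} if $\rho\notin2^{\mathbb Q}$. In this case the series $u=\sum_{j\in\mathbb Z}u_j(y-a)^j$ with $|u_j|\rho^j\to0$ as $|j|\to\infty$ form a valued field containing $\cO(D)$. We put $u^-=\sum_{j<0}u_j(y-a)^j$, so that $|u^-|_D\leq|u|_D$.

Suppose that $1\leq\nu(g)<\theta$, with $\theta$ an irrational number. By (\ref{product}), each root of $g$ lies in a unique disc $D$ with $|g|_D=2^{-\theta}$. We call these the {\it $\theta$-discs} of $g$. They are irrational, distinct ones are disjoint, and their radii are at most $2^{-\theta/\nu(g)}$.

\begin{lemma}\label{division}
Let $u\in A[1/g]$ satisfy $|u^-|_D\leq2^{-\lambda}$ on every $\theta$-disc $D$ of $g$. Then there is $h\in A$ with
$$\nu(u-h)\geq\lambda+\frac{\theta}{\nu(g)}-1\geq\lambda .$$
\end{lemma}
\begin{proof}
Write $u=f/g^j$. By Weierstrass division and partial fractions, $u=h+\sum_DS_D$, where $h\in\tilde A$ and $S_D\in\KK(y)$ is the sum of the polar parts of $u$ at the points of the $\theta$-disc $D=D(a,\rho)$.

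We have $u-S_D\in\cO(D)$. The function $S_D$ has an expansion in negative powers of $y-a$, valid for $|y-a|\geq\rho$, so this expansion is $u^-$. Since $D_0=D(a,\frac12)$, we obtain $|S_D|_{D_0}\leq2\rho\,|u^-|_D$. This gives the inequality with $h\in\tilde A$.

Finally, apply a $k$-linear retraction $k'\to k$ to the coefficients of $h\in k'[[x_1,\ldots,x_m]]$. This does not decrease $\nu(f-g^jh)$ and puts $h$ in $A$.
\end{proof}

\begin{lemma}\label{roots}
Let $Q\in A[T]$ be monic of degree $d\geq1$ and let $e=d!$. There is $\rho_Q>0$ such that every disc of radius $\rho<\rho_Q$ has a centre $a$ for which $Q$ splits into linear factors over the ring of power series in $w=(y-a)^{1/e}$ converging for $|w|^e\leq\rho$.
\end{lemma}
\begin{proof}
We may replace $Q$ by its reduced part, with discriminant $\Delta\neq0$. By the Puiseux theorem there is $0<\varepsilon\leq\frac12$ such that, at each root $b$ of $\Delta$, the roots of $Q$ are power series in $(y-b)^{1/e}$ converging for $|y-b|\leq\varepsilon$. Put $\rho_Q=\varepsilon^{2\nu(\Delta)+1}$ and let $D=D(a,\rho)$ with $\rho<\rho_Q$.

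Suppose that $D\subseteq D(b,\varepsilon)$ for such a $b$. If $b\in D$, we take $b$ as centre. Otherwise $\rho<|a-b|$, and the binomial series gives a root $(y-b)^{1/e}\in\cO(D)$, because the residue characteristic is zero. So $Q$ splits over $\cO(D)$.

In the remaining case $|\Delta(a)|\geq\varepsilon^{\nu(\Delta)}$. A root $\alpha$ of $Q|_{y=a}$ satisfies $|\alpha|\leq1$ and $|Q_T(a,\alpha)|\geq|\Delta(a)|$. Moreover,
$$|Q(y,\alpha)|_D\leq\rho\quad\mbox{and}\quad|Q_T(y,\alpha)-Q_T(a,\alpha)|_D\leq\rho .$$
As $\rho<|\Delta(a)|^2$, Hensel's lemma lifts each $\alpha$ to a root in $\cO(D)$.
\end{proof}

The next proof examines a quotient on a small level set of its denominator. An archimedean version of this device appears in Thilliez's work \cite{thilliez} on Joris's theorem.

\begin{proposition}\label{key}
Let $Q\in A[T]$ be monic of degree $d\geq1$. There is $C\geq1$ with the following property. If $f,g\in A$, $g\neq0$, and $\theta>C\nu(g)$ is an irrational number such that
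$$\nu\big(g^dQ(f/g)-g^{d+1}\big)\geq(d+1)\theta,$$
then $\nu(f-gh)\geq\theta/d$ for some $h\in A$.
\end{proposition}
\begin{proof}
Take $C\geq1$ with $2^{-C}<\rho_Q$. We may assume that $g$ is not a unit. Put $u=f/g$ and let $D$ be a $\theta$-disc of $g$. By (\ref{maximum}) we have $|Q(u)-g|_D\leq2^{-\theta}$, hence $|Q(u)|_D\leq2^{-\theta}$.

Lemma \ref{roots} applies to $D$. In the field of Laurent series in $w$ we get $Q(u)=\prod_{i=1}^d(u-\alpha_i)$, so $|u-\alpha_i|_D\leq2^{-\theta/d}$ for some $i$. Since $\alpha_i$ contains no negative power of $w$, it follows that $|u^-|_D\leq2^{-\theta/d}$. We conclude by Lemma \ref{division}.
\end{proof}

\section{Logarithmic forms along a solution}

In this section $B=A[Y_1,\ldots,Y_r]/\langle F\rangle$ is a domain containing $A$, with $\dim B_K=1$. Adding a redundant generator, we may assume $r\geq2$. Let $J\subseteq A[Y]$ be generated by the minors of size $r-1$ of the Jacobian matrix of $F$. Its image $J_B\subseteq B$ is the first Fitting ideal of $\Omega_{B/A}$.

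The smooth locus $X^{sm}$ of $X=\Spec B$ over $A$ is the complement of $V(J_B)$. Indeed, outside $V(J_B)$ the scheme $X$ is locally closed in an integral smooth relative curve, and it is open in that curve because $\dim B_K=1$. The converse is clear.

Let $\tau\in A^r$ be a solution with $J(\tau)\neq0$. The Jacobian matrix $M$ of $F$ at $\tau$ has rank $r-1$. As $A$ is factorial, $\ker M=Av$ for a vector $v\in A^r$ whose entries have no common factor.

\begin{proposition}\label{flow}
If $J(\tau)$ is not contained in any prime of height one, then there is $\Phi(t)=\tau+vt+\cdots\in A[[t]]^r$ with $F(\Phi)=0$.
\end{proposition}
\begin{proof}
Let $Z\subset X$ be the section defined by $\tau$. By hypothesis, its points over primes of height at most one lie in $X^{sm}$. Resolve the singularities of $X$, and then those of the strict transform of $Z$, by blowing up regular centres (see \cite{temkin}). We obtain a projective birational morphism $X'\to X$, which is an isomorphism over $X^{sm}$, such that $X'$ and the strict transform $Z'$ of $Z$ are regular.

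Consider the adjunction sequence of canonical sheaves relative to $A$:
$$0\longrightarrow\omega_{X'}\longrightarrow\omega_{X'}(Z')\longrightarrow\omega_{Z'}\longrightarrow0 .$$
Over $X^{sm}$ we have $\omega_{X'}=\Omega_{X/A}$, and the second map is the residue.

The Grauert--Riemenschneider theorem says that the higher direct images of the canonical sheaf of a regular scheme under a proper birational morphism vanish. It holds when the target is a Noetherian $\mathbb Q$-scheme with a dualizing complex (Murayama \cite{murayama}, Theorem B). Since $X$ is affine, we get $H^1(X',\omega_{X'})=0$.

The morphism $Z'\to\Spec A$ is birational between regular schemes. So the rational section $1$ of $\omega_{Z'}$ is regular: it is the Jacobian determinant of this morphism. Lifting it, we obtain a relative form $\eta$ on $X^{sm}$ whose only pole is a logarithmic pole along $Z$, with residue $1$.

In the completed local ring of $X_K$ at $\tau$ there is a parameter $t$ with $dt/t=\eta$. It is unique up to a factor in $K^*$, and we fix it by requiring $\frac{dY}{dt}(0)=v$. Let $\Phi\in K[[t]]^r$ be the expansion of $Y$.

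Let $R$ be the localization of $A$ at a prime of height one, and choose $i$ such that $v_i$ is a unit of $R$. The completion of $B\otimes_AR$ along $Z$ is $R[[u]]$ with $u=Y_i-\tau_i$. In it, $\eta=(u^{-1}+\sum_{j\geq0}a_ju^j)\,du$ with $a_j\in R$. Therefore
$$t=v_i^{-1}u\exp\Big(\sum_{j\geq0}\frac{a_j}{j+1}u^{j+1}\Big),$$
and $R[[t]]=R[[u]]$. Thus the coefficients of $\Phi$ belong to every such $R$, and hence to $A$.
\end{proof}

The following lemma is a simple case of the stability of exact complexes under perturbation (see Eisenbud \cite{eisenbud}).

\begin{lemma}\label{koszul}
Let $a,b\in A$ be nonzero and coprime. There is an integer $\ell\geq\max\{\nu(a),\nu(b)\}$ with the following property. If $a'\equiv a$ and $b'\equiv b$ modulo $\mm^{\ell+1}$, then $a',b'$ are coprime and, for $\alpha_1,\alpha_2\in A$ and $j\geq\ell$,
$$\nu(b'\alpha_1-a'\alpha_2)\geq j\quad\Longrightarrow\quad(\alpha_1,\alpha_2)\in A(a',b')+\mm^{j-\ell}A^2 .$$
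\end{lemma}
\begin{proof}
The Artin--Rees lemma gives such an $\ell$ for the pair $(a,b)$ itself. Suppose that $\nu(b'\alpha_1-a'\alpha_2)\geq j$ and that $i=\nu(\alpha_1,\alpha_2)<j-\ell$. Then $\nu(b\alpha_1-a\alpha_2)\geq i+\ell+1$. So there is $t$ with $\nu(t)\geq i-\ell$ and
$$(\alpha_1,\alpha_2)\equiv t(a,b)\equiv t(a',b')\pmod{\mm^{i+1}}.$$
Subtracting $t(a',b')$ and repeating proves the implication. If an irreducible $\pi$ divided $a'$ and $b'$, then $(a',b')/\pi$ would lie in $A(a',b')+\mm^jA^2$ for all $j$. This is impossible, since its order is less than $\nu(a',b')$.
\end{proof}

\begin{proposition}\label{lifting}
Let $a,b,\ell$ be as in the previous lemma. There is $N_0$ such that every $\sigma\in A^r$ with
$$\nu(F(\sigma))\geq N\geq N_0\quad\mbox{and}\quad a,b\in J(\sigma)+\mm^{\ell+1}$$
satisfies $\nu(\sigma-\tau)\geq N-3\ell$ for some solution $\tau$.
\end{proposition}
\begin{proof}
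Take $N_0=\beta_F(3\ell+1)$. There is a solution $\tau$ such that $\xi=\sigma-\tau$ has order $c>3\ell$. It suffices to find a solution closer to $\sigma$ whenever $c<N-3\ell$.

Put $j=c+3\ell+1\leq\min\{N,2c\}$. The ideal $J(\tau)$ contains elements $a',b'$ as in Lemma \ref{koszul}. In particular Proposition \ref{flow} applies to $\tau$. By Taylor's formula, $\nu(M\xi)\geq j$.

Choose $r-1$ rows of $M$ and let $\Delta$ be the vector of their signed maximal minors. Then $\Delta\in\ker M=Av$, and Cramer's rule gives $\nu(\Delta_i\xi-\xi_i\Delta)\geq j$ for every $i$. Letting the rows vary, we obtain
$$\nu(v)\leq\nu(a')\leq\ell\quad\mbox{and}\quad J(\tau)\,\xi\subseteq Av+\mm^jA^r .$$
Write $a'\xi\equiv\alpha_1v$ and $b'\xi\equiv\alpha_2v$ modulo $\mm^j$. Then $\nu(b'\alpha_1-a'\alpha_2)\geq j-\ell$, so $\nu(\alpha_1-ta')\geq j-2\ell$ for some $t\in A$. Dividing $a'(\xi-tv)$ by $a'$, we get
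$$\nu(\xi-tv)\geq j-3\ell=c+1 .$$
In particular $\nu(t)\geq c-\ell>0$. So $\Phi(t)$ is a solution in $A^r$, congruent to $\tau+tv$ modulo $\mm^{2c-2\ell}$. Therefore $\nu(\sigma-\Phi(t))>c$.
\end{proof}

\section{Relating approximate and exact solutions}

We use a variant of the ultraproduct method of \cite{bdld} that records orders up to a constant factor. Fix a sequence of positive integers $(c_n)$ and a nonprincipal ultrafilter on the set of indices. All limits in this section are taken along this ultrafilter.

We call a sequence $(a_n)$ in $A$ {\it negligible} if $\nu(a_n)/c_n\to\infty$. Let $\cA$ be the ring of sequences in $A$ modulo the negligible ones. Since $\nu$ is a valuation, $\cA$ is a domain. It contains $A$, as the constant sequences, and the derivations $\partial/\partial x_i$ extend to it.

\begin{lemma}\label{ring} The ring $\cA$ has the following properties.
\begin{enumerate}
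\item If $\pi\in A$ is irreducible, then $\pi\cA$ is prime and $\pi\cA\cap A=\pi A$.
\item $\cA$ is integrally closed in $\cA_K$.
\item Every element of $\cA$ that is algebraic over $K$ belongs to $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class of $(a_n)$ lies in $\pi\cA$ if and only if $\nu_\pi(a_n)/c_n\to\infty$. So (1) follows from Theorem \ref{izumi} and Krull's intersection theorem.

Suppose that $a/(\pi_1\cdots\pi_l)$ is integral over $\cA$, with $a\in\cA$ and $\pi_i\in A$ irreducible. Then $\pi_1$ divides a power of $a$, hence it divides $a$. This gives (2) by induction on $l$.

For (3), note that $K\cap\cA=A$ by (1). So it is enough to consider a root $(h_n)$ of a monic $Q\in A[T]$. Extend $\nu$ to a splitting field of $Q$. As $(Q(h_n))$ is negligible, $\nu(h_n-\alpha)/c_n\to\infty$ for some root $\alpha$ of $Q$. A subsequence of $(h_n)$ converges to $\alpha$, so $\alpha\in A$ by completeness. The class of $(h_n)$ is then $\alpha$.
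\end{proof}

By a {\it model} we mean a finitely generated $A$-subalgebra $B\subseteq\cA$ with $\dim B_K=1$. We will enlarge a given model until Proposition \ref{lifting} applies.

\subsection{The generic fibre}

\begin{proposition}\label{generic}
Every model $B$ is contained in a model whose generic fibre is smooth over $K$.
\end{proposition}
\begin{proof}
The normalization of $B_K$ is generated over $B_K$ by finitely many elements $u\in\Frac\cA$. We may choose them transcendental over $K$, by adding a transcendental element of $B$ if necessary. It suffices to show that each $u$ has a multiple in $\cA$ by a nonzero element of $A$.

The conductor has finite codimension over $K$ in the normalization. So it contains $Q(u)$ for some monic $Q\in K[T]$ of degree $d\geq1$, and then $Q(u),uQ(u)\in B_K$. Replace $u$ by $au$ and $Q(T)$ by $a^dQ(T/a)$ for a sufficiently divisible $a\in A\setminus\{0\}$. We may thus assume
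$$Q\in A[T],\qquad g:=Q(u)\in B\setminus\{0\},\qquad f:=uQ(u)\in B .$$

Choose representatives $(f_n)$ and $(g_n)$. The limit of $\nu(g_n)/c_n$ is finite, whereas $E_n=g_n^dQ(f_n/g_n)-g_n^{d+1}$ is negligible. Choose irrational numbers $\theta_n\leq\nu(E_n)/(d+1)$ with $\theta_n/c_n\to\infty$. For all $n$ in a set of the ultrafilter, Proposition \ref{key} gives $h_n\in A$ with $\nu(f_n-g_nh_n)\geq\theta_n/d$. Hence $f\in g\cA$, that is, $u\in\cA$.
\end{proof}

\subsection{The fibres in codimension one}

\begin{lemma}\label{smoothening}
Every model is contained in a normal model $B$ for which there is $\delta\in A\setminus\{0\}$ such that $\delta\in J_B$ and $J_B\not\subseteq\pi\cA$ for each irreducible factor $\pi$ of $\delta$.
\end{lemma}
\begin{proof}
By Proposition \ref{generic} we may assume that $B[1/\delta]$ is smooth over $A$ for some $\delta\neq0$. Let $\pi$ be an irreducible factor of $\delta$.

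The localization of $\cA$ at $\pi\cA$ is a local domain whose maximal ideal is generated by $\pi$. Its quotient by $\bigcap_j\langle\pi^j\rangle$ is a discrete valuation ring $\Lambda\supseteq A_{\langle\pi\rangle}$ with uniformizer $\pi$. The inverse image of $\pi\Lambda$ in $B$ is $\mathfrak p=B\cap\pi\cA$, and $B[\mathfrak p/\pi]$ is again a model. By Theorem \ref{neron}, finitely many such replacements make $B$ smooth at $\mathfrak p$. They do not change $B[1/\pi]$, so we can treat the factors of $\delta$ one after another.

Finally, replace $B$ by its normalization. This is finite over $B$ by excellence, and it lies in $\cA$ by Lemma \ref{ring}(2). It changes nothing over the smooth locus. A power of $\delta$ now has the required properties.
\end{proof}

For $\pi$ dividing $\delta$, the ideal generated by $J_B$ in $\cA/\pi\cA$ is now nonzero. We need to show that it contains a nonzero element of $A/\pi A$. The next lemma is the reason. Its proof is the norm argument used for quotients of smooth relative curves (compare the appendix of \cite{raynaud}).

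\begin{lemma}\label{norm}
Let $L$ be an algebraically closed field. Let $C$ be a normal, flat, finitely generated $L[[z]]$-algebra whose generic fibre has pure dimension one, and let $J_C$ be the first Fitting ideal of $\Omega_{C/L[[z]]}$. For any $L[[z]]$-homomorphism $C\to\cO=L[[s,z]]$, the ideal generated by $J_C$ in $\cO/z\cO=L[[s]]$ is either zero or the unit ideal.
\end{lemma}
\begin{proof}
Suppose that it is neither. Let $\mathfrak q\supseteq J_C$ be the inverse image of the maximal ideal of $\cO$, and let $S$ be the completion of $C_{\mathfrak q}$. It is a normal domain of dimension two with residue field $L$. As $\mathfrak qL[[s]]\neq0$, the homomorphism $S\to\cO$ is finite. By dimension it is also injective.

By lying over, $\mathfrak P=S\cap z\cO$ is the only prime of height one of $S$ that contains $z$. Since $z$ is a uniformizer of $\cO_{z\cO}$, it is also one of $S_{\mathfrak P}$. By normality $\mathfrak P=zS$, so $S/zS\subseteq L[[s]]$.

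The module $\cO\otimes_SS_{\mathfrak P}$ is finite free over $S_{\mathfrak P}$, and its reduction modulo $z$ is $L((s))$. The norm of $s$ belongs to $S$. It therefore reduces modulo $z$ to the norm $t$ of $s$ for the extension $L((s))/\Frac(S/zS)$. This extension is totally ramified, so $t$ is a uniformizer of the normalization of $S/zS$.

Since $t\in S/zS$, we get $S/zS=L[[t]]$. Hence $C$ is smooth at $\mathfrak q$, which contradicts $J_C\subseteq\mathfrak q$.
\end{proof}

\begin{proposition}\label{codim}
Every model is contained in a model $B$ such that $J_B\cA$ contains two nonzero coprime elements of $A$.
\end{proposition}
\begin{proof}
Take $B=A[Y]/\langle F\rangle$ and $\delta$ as in Lemma \ref{smoothening}, and let $\pi$ be an irreducible factor of $\delta$. Put
$$R=A_{\langle\pi\rangle},\qquad\kappa=R/\pi R,\qquad\mathcal R=\cA\otimes_AR,\qquad T=\mathcal R/\pi\mathcal R .$$
Then $T$ is a domain containing $\kappa$, and $J_BT\neq0$. We claim that $J_BT=T$. Suppose the contrary.

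Some derivative $\partial\pi/\partial x_i$ has order $\nu(\pi)-1$, so it is a unit of $R$. Hence there is a derivation $\partial$ of $\mathcal R$, preserving $R$, with $\partial\pi=1$. The Taylor homomorphism
$$\mathcal R\longrightarrow T[[z]],\qquad a\longmapsto\sum_{j\geq0}(\partial^ja\bmod\pi)\frac{z^j}{j!},$$
sends $\pi$ to $z$ and $R$ into $\kappa[[z]]$. It sends the generators of $B$ to a solution $Y(z)$ of $F$ with entries in $T[[z]]$.

Let $L$ be an algebraic closure of $\kappa$. The map $R\to L[[z]]$ is flat and its fibres are field extensions in characteristic zero. So it is regular, and $C=B\otimes_AL[[z]]$ is normal. Also, $C$ is flat over $L[[z]]$ and $C[1/z]$ is smooth of pure dimension one. Let $n_0$ be given by Theorem \ref{elkik} for $F$ over $L[[s,z]]$.

Let $T_0\subseteq T$ be the $\kappa$-algebra generated by the coefficients of $Y(z)$ of index less than $n_0$. It is a finitely generated domain, and $J(Y(0))$ generates a nonzero proper ideal of it. Choose a curve in $\Spec T_0$ that meets the zero set of this ideal without being contained in it. A branch of the curve at a point of intersection gives a $\kappa$-homomorphism $T_0\to L[[s]]$ under which the ideal remains nonzero and proper.

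The image of the truncation of $Y(z)$ is a solution modulo $z^{n_0}$ in $L[[s,z]]$. By the choice of $n_0$, it agrees modulo $z$ with an exact solution. This contradicts Lemma \ref{norm} and proves the claim.

Since $J_B\mathcal R$ contains a power of $\pi$, the claim gives $J_B\mathcal R=\mathcal R$. So $J_B\cA\cap A\not\subseteq\pi A$ for every irreducible factor $\pi$ of $\delta$. By prime avoidance, $J_B\cA\cap A$ contains a nonzero element coprime to $\delta$. It also contains $\delta$.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero, $A=k[[x_1,\ldots,x_m]]$ and $K=\Frac A$. Let $F$ be a finite system in $A[Y_1,\ldots,Y_r]$ such that $K[Y]/\langle F\rangle$ is zero or has dimension at most one. Then there is $\lambda$ such that $\beta_F(c)\leq\lambda c$ for all $c\geq1$.
\end{theorem}
\begin{proof}
Suppose not. For each $n\geq1$ there are $c_n\geq1$ and $\sigma_n\in A^r$ such that $\nu(F(\sigma_n))\geq nc_n$ and no solution is congruent to $\sigma_n$ modulo $\mm^{c_n}$. Form $\cA$ with this sequence $(c_n)$. The class $\sigma\in\cA^r$ of $(\sigma_n)$ satisfies $F(\sigma)=0$, so the domain $A[\sigma]_K$ has dimension at most one.

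If the dimension is zero, then $\sigma\in A^r$ by Lemma \ref{ring}(3). Thus $\sigma$ is a solution and $(\sigma_n-\sigma)$ is negligible, a contradiction.

Otherwise $A[\sigma]$ is a model. By Proposition \ref{codim} it lies in a model
$$B=A[\sigma,\sigma']=A[Y,Y']/\langle G\rangle$$
such that $J_B\cA$ contains nonzero coprime elements $a,b\in A$. Let $J$, $\ell$ and $N_0$ be as in Section 3 for $G,a,b$, and choose representatives $(\sigma_n')$ of $\sigma'$. For all $n$ in a set of the ultrafilter we have
$$\nu(G(\sigma_n,\sigma_n'))\geq N_0+c_n+3\ell\quad\mbox{and}\quad a,b\in J(\sigma_n,\sigma_n')+\mm^{\ell+1}.$$
By Proposition \ref{lifting}, $(\sigma_n,\sigma_n')$ is congruent modulo $\mm^{c_n}$ to a solution of $G$. Since $F\subseteq\langle G\rangle$, the first $r$ entries of this solution form a solution of $F$. This is again a contradiction.
\end{proof}

\begin{corollary}
Over an excellent Henselian regular local ring containing $\mathbb Q$, every polynomial system in two unknowns has a linearly bounded Artin function. In particular, this holds over $k[[x_1,\ldots,x_m]]$ and over $\mathbb C\{x_1,\ldots,x_m\}$.
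\end{corollary}
\begin{proof}
The zero system is trivial, and any other system satisfies the hypothesis of Theorem \ref{main} over the completion. By \cite{popescu}, solutions in the completion can be approximated to any order by solutions in the given ring.
\end{proof}

\begin{remark}
The proof does not give a value for $\lambda$. It uses characteristic zero in Lemma \ref{roots} and in Propositions \ref{flow} and \ref{codim}, and we make no claim in positive characteristic.
\end{remark}

\section{The branches $X^p=Y^q$}

Let $2\leq p<q$ be coprime and let $\beta$ be the Artin function of $P=X^p-Y^q$. The solutions of $P$ in $A$ are the pairs $(h^q,h^p)$ with $h\in A$.

The form $\omega=pY\,dX-qX\,dY$ is logarithmic along $P=0$, in the sense that
\begin{equation}\label{saito}
X^{p-1}\omega=Y\,dP-qP\,dY .
\end{equation}
Such relations are due to Saito \cite{saito}. Abreu and Hernandes (\cite{abreu}, Section 4) use them to evaluate a logarithmic form of a semiroot along a nearby branch. We evaluate $\omega$ along an approximate solution.

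\begin{proposition}\label{upper}
If $c\geq1$ and $N\geq qc$ are integers such that
$$N+\max\{0,\,2p\sqrt N-pq\}\geq(p+q)c,$$
then $\beta(c)\leq N$.
\end{proposition}
\begin{proof}
Let $f,g\in A$ be such that $E=f^p-g^q$ is nonzero and $\nu(E)\geq N$. If $\nu(g)\geq c$, then $\nu(f)\geq c$ and we take the solution $(0,0)$. Otherwise $q\nu(g)<N$. So $\nu(g)=pn<c$ and $\nu(f)=qn$ for some $n\in\mathbb N$.

Choose $i,j\in\mathbb N$ with $iq-jp=1$, and put $u=f^i/g^j$ and $\phi=f^p/g^q$. Then $\nu(u)=n$, $u^p=g\phi^i$ and $u^q=f\phi^j$. As $\nu(\phi-1)\geq N-pqn>0$, we get
\begin{equation}\label{powers}
\nu(f-u^q,\ g-u^p)\geq N-(q-1)pn\geq c .
\end{equation}
If $n=0$, then $u\in A$ and we are done. Assume $n\geq1$ and put
$$\lambda=\frac{N-(pq-p-q)n}{p+q}>n,\qquad W=pgf_y-qfg_y\in\tilde A .$$
We have $\phi_y/\phi=W/(fg)$. By (\ref{saito}), $f^{p-1}W=gE_y-qEg_y$, so $\nu(W)\geq(p+q)\lambda-1$.

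Fix an irrational $\theta$ with $pn<\theta<p\lambda$, and let $D=D(a,\rho_D)$ be a $\theta$-disc of $g$. We claim that $|\phi-1|_D<1$.

Write $|\cdot|_\rho$ for the norm on $D(a,\rho)$. By (\ref{product}), the function $\rho\mapsto|\phi-1|_\rho$ is continuous and piecewise of the form $\gamma\rho^l$. Here $l$ is the number of zeros minus the number of poles of $\phi-1$ in the disc. Its value at $\frac12$ is less than $1$.

If the claim fails, let $\rho_1\geq\rho_D$ be the largest radius at which this function equals $1$. Take $\rho\notin2^{\mathbb Q}$ slightly larger than $\rho_1$. Then $l\neq0$ and $|\phi|_\rho=1$. Factoring $\phi-1$, we see that $(y-a)\phi_y/(\phi-1)$ equals $l$ plus terms of norm less than $1$. Hence
$$|\phi-1|_\rho=\rho\,|\phi_y|_\rho=\frac{\rho\,|W|_\rho}{|g|_\rho^{(p+q)/p}}\leq2^{-(p+q)(\lambda-\theta/p)}<1 .$$
Letting $\rho$ tend to $\rho_1$ gives a contradiction. This proves the claim.

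It follows that $|u|_D=2^{-\theta/p}$ on every $\theta$-disc. We apply Lemma \ref{division} with $\theta$ close to $p\lambda$. Since $\nu$ takes integer values, we find $h\in A$ with $\nu(u-h)\geq\lambda+\lambda/n-1>n$. Therefore
$$\nu(u^q-h^q,\ u^p-h^p)\geq(p-1)n+\lambda+\frac\lambda n-1=\frac{N+p^2n+N/n-pq}{p+q}.$$
We have $N/n>pq$ and $p^2n+N/n\geq2p\sqrt N$, so the right-hand side is at least $c$. Together with (\ref{powers}), this shows that $(f,g)\equiv(h^q,h^p)$ modulo $\mm^c$.
\end{proof}

For the lower bound we use approximate roots (see \cite{pampu}). If $g$ is a monic polynomial in $y$ of degree $pn$, its $p$-th {\it approximate root} $H$ is the polynomial part of the expansion of $g^{1/p}$ at infinity. It satisfies $\deg(g-H^p)\leq(p-1)n-1$, with equality exactly when the coefficient of $y^{-1}$ in $g^{1/p}$ is nonzero.

We call $n$ {\it admissible} if it is an odd positive multiple of the odd part of $pq$.

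\begin{lemma}\label{pairs}
For admissible $n$ there are monic $f,g\in\overline{\mathbb Q}[y]$, of degrees $qn$ and $pn$, such that
$$\deg(f^p-g^q)\leq(pq-p-q)n+2\quad\mbox{and}\quad\deg(g-H^p)=(p-1)n-1 .$$
\end{lemma}
\begin{proof}
By the Nullstellensatz we may work over $\mathbb C$. For a monic pair of these degrees, put $\phi=f^p/g^q$ and $W=pgf_y-qfg_y=fg\,\phi_y/\phi$. The first condition is equivalent to $\deg W\leq1$. This amounts to $(p+q)n-3$ equations in the $(p+q)n$ coefficients of $f$ and $g$.

By Zannier's theorem on the sharpness of Davenport's bound \cite{zannier}, there is such a pair with $\deg(f^p-g^q)=(pq-p-q)n+1$. For this pair $W$ is a nonzero constant, so $f$ and $g$ are coprime and squarefree. Let $\mathcal V$ be an irreducible component of $\{\deg W\leq1\}$ through it. Then $\dim\mathcal V\geq3$.

From now on $f,g\in\mathbb F[y]$ is the generic pair, where $\mathbb F=\mathbb C(\mathcal V)$. These polynomials are coprime and squarefree, and $W\neq0$. Write $g^{1/p}=H+\epsilon$, and note that $\epsilon\neq0$. It suffices to derive a contradiction from $\epsilon=O(y^{-2})$.

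Let $\partial$ be a $\mathbb C$-derivation of $\mathbb F$, acting on coefficients, and put
$$V=pg\,\partial f-qf\,\partial g=fg\,\frac{\partial\phi}{\phi},\qquad U=f_y\,\partial g-g_y\,\partial f,\qquad\mathcal D=W\partial-V\frac{d}{dy}.$$
The function $\phi-1$ vanishes at infinity to order $e=(p+q)n-1-\deg W$, so $\deg V\leq1+\deg W$. The $\mathbb F$-linear map $\partial\mapsto V$ is injective, because $f$ and $g$ are monic and coprime. Since $\dim\mathcal V\geq3$, this forces $\deg W=1$ and $e=(p+q)n-2$.

A direct computation gives $\mathcal D\phi=0$ and $\mathcal Dg=pUg$. As $\mathcal D$ raises degrees by at most one, $\deg U\leq1$. Hence the polynomial
$$\mathcal DH-UH=U\epsilon-\mathcal D\epsilon=O(y^{-1})$$
is zero. So $\psi=H^p/g$ satisfies $\mathcal D\psi=0$ for every $\partial$. This means that $d\phi$ and $d\psi$ are proportional in $\Omega_{\mathbb F(y)/\mathbb C}$, that is, $\phi$ and $\psi$ are algebraically dependent over $\mathbb C$.

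The curve with function field $\mathbb C(\phi,\psi)$ is dominated over $\mathbb F$ by the $y$-line, so it is rational. Write $\mathbb C(\phi,\psi)=\mathbb C(\chi)$ and $\phi=R(\chi)$ with $R\in\mathbb C(T)$. Since $\psi$ is nonconstant in $y$, we have $\deg\chi\leq\deg\psi\leq pn$. The value $\chi(\infty)$ lies in $R^{-1}(1)\subset\mathbb P^1(\mathbb C)$, so we may assume that it is $\infty$.

Let $e_1$ and $e_2$ be the ramification indices of $\chi$ and $R$ at infinity. Then $e_1e_2=e>pn\geq e_1$, so $e_2\geq2$. A finite pole of $\chi$ is thus a ramification point of $\phi$ over $1$, hence a root of $W$. If there is such a pole, it is unique and simple, and $e_2=2$. But then $\deg\chi=e/2+1=(p+q)n/2>pn$, which is impossible.

So $\chi$ is a polynomial, and its degree divides both $e$ and $\deg\phi=pqn$. These integers are coprime because $n$ is admissible. Therefore $\phi=R(ay+b)$ with $a,b\in\mathbb F$. Then $\mathbb F$ is algebraic over $\mathbb C(a,b)$, contradicting $\dim\mathcal V\geq3$.
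\end{proof}

\begin{theorem}\label{binomial}
Let $m\geq2$. The Artin function of $X^p-Y^q$ satisfies $\beta(c)\leq(p+q)c$ for all $c\geq1$. If $k$ contains $\overline{\mathbb Q}$, there is a constant $C=C(p,q)$ such that, for all large $c$,
$$(p+q)c-C\sqrt c\ \leq\ \beta(c)\ \leq\ (p+q)c-\sqrt c .$$
\end{theorem}
\begin{proof}
The upper bounds follow from Proposition \ref{upper}, with $N=(p+q)c$ and $N=(p+q)c-\lceil\sqrt c\,\rceil$ respectively.

For the lower bound, take $f,g,H$ as in Lemma \ref{pairs} and an integer $b\geq1$. Write $x=x_1$ and $y=x_m$. For a monic polynomial $G$ of degree $d$, put $\hat G=x^{(b+1)d}G(y/x^{b+1})\in A$. Its initial form is $y^d$. By Lemma \ref{pairs},
$$\nu(\hat f^p-\hat g^q)\geq pqn+b\big((p+q)n-2\big),$$
and the initial form of $\hat g-\hat H^p$ is a nonzero constant times
$$x^{(b+1)(n+1)}\,y^{(p-1)n-1}.$$
This monomial has degree $c_0=pn+b(n+1)>pn$.

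Suppose that $\nu(\hat g-h^p)>c_0$ for some $h\in A$. Multiplying $h$ by a $p$-th root of unity, we may assume that its initial form is $y^n$. Then $\hat g-\hat H^p$ has the same initial form as
$$h^p-\hat H^p=(h-\hat H)(h^{p-1}+\cdots+\hat H^{p-1}).$$
The latter initial form is divisible by $y^{(p-1)n}$, a contradiction. Consequently
$$\beta(c)>pqn+b\big((p+q)n-2\big)\quad\mbox{whenever}\quad c>pn+b(n+1).$$

Given a large $c$, choose an admissible $n=\sqrt c+O(1)$ and the largest $b$ allowed by this condition. Then $b=O(\sqrt c)$ and $bn=c-O(\sqrt c)$, which gives the lower bound.
\end{proof}

\end{document}
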